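\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,mathrsfs}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{term}[thm]{Terminology}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\A}{{\mathscr A}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Measure hyperbolicity and the fibers of the Iitaka fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the integers $k$ for which Kobayashi's conjecture on measure hyperbolicity holds for all projective manifolds whose Iitaka fibration has $k$-dimensional fibers: it holds if and only if $k \leq 2$. For $k=3$, the counterexamples are explicit and defined over $\Q$. The same estimates show that the Oka principle fails for smooth projective families of Oka surfaces.
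\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The pseudovolume of a projective manifold}

Let $X$ be a complex manifold of dimension $n$, and let $\BB^n \subset \C^n$ be the unit ball. The Kobayashi--Eisenman pseudovolume of $\omega \in \bigwedge^n T_xX$ is
$$ \Psi_X(\omega) = \inf \left\{ |\lambda|^2 : \omega = \lambda \, dF_0(\partial_1 \wedge \dots \wedge \partial_n) \right\}, $$
where $F$ ranges over the holomorphic maps $\BB^n \to X$ with $F(0)=x$. Any holomorphic map $G:X' \to X$ between manifolds of equal dimension satisfies $G^*\Psi_X \leq \Psi_{X'}$. One calls $X$ measure hyperbolic if $\Psi_X$ gives positive mass to all nonempty open sets.

By results of Griffiths and Kobayashi--Ochiai, projective manifolds of general type are measure hyperbolic. Kobayashi conjectured the converse; see \cite{Ko76,Vo03}. For surfaces, the conjecture follows from the work of Green--Griffiths \cite{GG80} and Mori--Mukai \cite{MM83}. Wu and Zhou \cite{WZ26} recently disproved it in dimension at least $1000$, by blowing up abelian varieties with generic periods along randomly translated centers.

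If $\kappa(X) \geq 0$, then the Iitaka fibration of $X$ has fibers of Kodaira dimension zero and of dimension $k = \dim X - \kappa(X)$. The conjecture predicts that $\Psi_X$ degenerates as soon as $k>0$. This is elementary for $k=1$, while the examples of \cite{WZ26} have $k \geq 1000$. The case $k=2$ is not a formal consequence of the theorem on surfaces, since large balls in one fiber need not deform far into the neighboring fibers. Our main result locates the threshold.

\begin{thm}\label{main}
Let $k$ be a positive integer.

$(a)$ If $k \leq 2$ and $X$ is a projective manifold with $\kappa(X) = \dim X - k \geq 0$, then $\Psi_X$ vanishes on a dense Zariski open set.

$(b)$ If $k \geq 3$, there is a projective manifold $X$ with $\kappa(X) = \dim X - k$ such that $\Psi_X$ is locally bounded below by a volume form on an open set of full measure. For $k=3$, such manifolds exist over $\Q$ in every dimension $n \geq 7$.
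\end{thm}

The sevenfold is obtained from the Jacobians of the curves
$$ u^2 = (x^3-x)(x-a_1)(x-a_2)(x-a_3)(x-a_4) $$
by blowing up each Jacobian along its curve and letting each $a_i$ vary on a curve of genus two. We do not decide the case $k=3$ in dimensions $3$ to $6$. In particular, nothing is claimed about Calabi--Yau threefolds. Nor does part $(b)$ concern the birationally invariant form of the conjecture, in which $F$ may be meromorphic.

\subsection{The approach by variation of periods}

Both parts of the theorem come down to a family $\A \to B$ of abelian varieties of dimension $g$, blown up along a subvariety $Z$ of codimension two. A surface which meets $Z$ at an isolated point cannot be lifted to the blowup. Winkelmann \cite{Wi07} used blowups of abelian threefolds to constrain Brody curves, and the strategy of rescaling a ball of large Jacobian until it produces such an intersection is taken from \cite{WZ26}. There, the intersection comes from quantitative equidistribution in a single abelian variety. Here the abelian variety moves, and a qualitative intersection property is enough. The relation between the Kodaira--Spencer map and the rank of the Betti map, which we use in a quantitative form, is studied for sections of abelian schemes in \cite{ACZ20}.

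The following count explains the threshold, although it is not part of the proof. A large ball which lifts to the blowup looks like a tube of length $N$ and bounded width around a complex line in a fiber. For the underlying real plane to remain a complex line in a nearby fiber, $g-1$ equations have to hold on $B$. If they are independent, the tube has width $1/N$ in $g-1$ directions of the base, and its Jacobian is of order $N^{2-g}$. This tends to zero when $g \geq 3$. When $g=2$, an exponential parametrization of the tube gains an unbounded factor.

\subsection{Families of entire curves}

The customary way to prove that $\Psi_X$ vanishes somewhere is to find a nondegenerate map $\Delta^{n-1} \times \C \to X$, where $\Delta$ is the unit disc. Such maps are not always available in Theorem \ref{main}$(a)$.

\begin{thm}\label{second}
$(a)$ There is a projective threefold $X$ with $\kappa(X)=1$ such that $\Psi_X$ vanishes on a dense Zariski open set, but every holomorphic map $\Delta^2 \times \C \to X$ has rank at most two everywhere.

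$(b)$ There is a smooth projective morphism onto $\Delta \times \C^*$, all of whose fibers are Oka surfaces, which has a continuous section but no holomorphic section.
\end{thm}

L\'arusson \cite{La12} asked whether a proper submersion with Oka fibers is an Oka map. This is true for families of tori \cite{La12} and for projective rationally connected fibers \cite{DGX26}. It fails without properness \cite[Example 6.6]{FL11}, by a theorem of Eremenko on omitted values in families of entire functions \cite{Er06}. Part $(b)$ shows that it fails for projective morphisms of relative dimension two.

\section{Description of the families}

Let $\A \to B$ be a holomorphic family of polarized abelian varieties of dimension $g \geq 2$ over a connected manifold of dimension $m$, with fibers $A_y$. Over a simply connected open set $U \subset B$, or over the universal cover of $B$, we have
$$ \A_U = (U \times \C^g)/\Lambda. $$
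Here $\Lambda \subset \R^g \times \R^g$ is a lattice, and $(a,b) \in \Lambda$ acts by $(y,z) \mapsto (y,z+a+\tau(y)b)$. The matrix $\tau$ is holomorphic and symmetric, and $Y = \im \tau$ is positive definite. For $\beta = (a,b) \in \R^{2g}$, put $\beta_y = a + \tau(y)b$. The equation $z = \beta_y$ defines the real Betti coordinates $(a,b)$ of a point $(y,z)$. In particular, $b = Y^{-1}\im z$.

The $\C^g$-valued form
\begin{equation}\label{eta}
\eta = (\eta_1,\dots,\eta_g) = dz - (d\tau) b = da + \tau \, db
\end{equation}
is of type $(1,0)$ and invariant under $\Lambda$. Since $\eta - \bar\eta = 2iY db$, we have
\begin{equation}\label{dbar}
\bar\partial b = \tfrac{i}{2} Y^{-1}\bar\eta.
\end{equation}

Let $Z \subset \A$ be a closed analytic subset of pure codimension two. We write $\tilde Z$ for its preimage in $U \times \C^g$, and $Z_y$, $\tilde Z_y$ for the fibers over $y$.

\begin{term}
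A holomorphic map from a manifold to $\A$ (or to $U \times \C^g$) is \emph{admissible} if the preimage of $Z$ (or of $\tilde Z$) is locally the zero set of a single holomorphic function, possibly the zero function.
\end{term}

Maps which factor through the blowup of $Z$ are admissible, and admissibility is preserved by precomposition with holomorphic maps. If the source of an admissible map is a surface, then the preimage of $Z$ has no isolated points.

\begin{definition}
We consider two conditions on a point $y \in B$.

(H) For every complex affine plane $P \subset \C^g$, the set $P \cap \tilde Z_y$ has an isolated point.

(KS) For every nonzero $v \in \C^g$, the linear map
$$ T_yB \longrightarrow \C^g/\C v, \qquad V \longmapsto d\tau(V) Y^{-1} \bar v $$
has rank at least two.
\end{definition}

Condition (KS) is open, because ${\mathbb P}^{g-1}$ is compact. It can only hold if $g \geq 3$. In \S2.1 and \S2.2, we construct families in which both conditions hold almost everywhere. In \S2.3, we give a second order substitute for (KS) when $g=2$.

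\subsection{Planes and subvarieties of codimension two}

\begin{lemma}\label{stable}
Let $F_\nu$ be holomorphic maps from an open subset of $\C^2$ to $U \times \C^g$ which converge locally uniformly to $F$. If $F^{-1}(\tilde Z)$ has an isolated point, then so does $F_\nu^{-1}(\tilde Z)$ for large $\nu$.
\end{lemma}

\begin{proof}
Let $s_0$ be the isolated point, and choose coordinates near $F(s_0)$. The map $(s,p) \mapsto F(s)-p$, with $p \in \tilde Z$, goes from an analytic set of pure dimension $m+g$ to $\C^{m+g}$. It has an isolated zero at $(s_0,F(s_0))$. By Rouch\'e's theorem on analytic sets \cite[\S 10]{Ch89}, for large $\nu$ the map $(s,p) \mapsto F_\nu(s)-p$ has a finite nonempty set of zeros in a fixed neighborhood of this point.
\end{proof}

\begin{lemma}\label{planes}
Condition $\mathrm{(H)}$ is open. If $Z_y$ is nonempty and of pure dimension $g-2$, then $\mathrm{(H)}$ holds at $y$ in each of the following cases:

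$(a)$ $g=2$;

$(b)$ $g=3$ and $Z_y$ is a smooth curve of genus three embedded in its Jacobian $A_y$;

$(c)$ $A_y$ is simple.
\end{lemma}

\begin{proof}
Suppose that $y_\nu \to y$ and that (H) fails at $y_\nu$ for a plane $P_\nu$. After translating by $\Lambda$ and passing to a subsequence, the $P_\nu$ converge to a plane $P$. By Lemma \ref{stable}, (H) fails at $y$ for $P$. This proves openness.

In each of the three cases, $P \cap \tilde Z_y$ is discrete for every affine plane $P$. This is clear in $(a)$. In $(b)$, a nonzero holomorphic $1$-form would otherwise vanish on an open subset of the curve. In $(c)$, we use Ax's theorem \cite[Theorem 1]{Ax72}. For a subvariety $V$ of a simple abelian variety of dimension $g$ and an affine subspace $P$ of its universal cover, it says that any positive-dimensional component $W$ of $P \cap \tilde V$ satisfies $g \leq \dim V + \dim P - \dim W$. This is impossible if $\dim V = g-2$ and $\dim P = 2$.

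It remains to see that $P \cap \tilde Z_y$ is never empty. Fix a plane $P_0$ through the origin. The map $\tilde Z_y \to \C^g/P_0$ has discrete fibers, and its source and target have pure dimension $g-2$, so it is open. Thus $Z_y + P_0$ is open in $A_y$. An open set invariant under $P_0$ is also invariant under the closure $T$ of the image of $P_0$ in $A_y$. Hence $Z_y+P_0 = Z_y + T$ is compact as well, and it is all of $A_y$. In other words, every translate of $P_0$ meets $\tilde Z_y$.
\end{proof}

\subsection{Hyperelliptic Jacobians and universal families}

Fix a smooth projective curve $C$ of genus two and a nonconstant rational function on it, both defined over $\Q$. Let $m \geq 4$, and let $a_1,\dots,a_4$ be the pullbacks of this function from the first four factors of $C^m$. Let $B \subset C^m$ be the Zariski open set where the $a_i$ are finite, distinct, different from $0,\pm 1$, and have nonzero differentials. Over $B$ we have the smooth family of genus three curves
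$$ u^2 = R(x), \qquad R(x) = (x^3-x)\prod_{i=1}^4 (x-a_i). $$
Let $\A \to B$ be its Jacobian, and let $Z \subset \A$ be the family of curves, embedded using the point at infinity.

\begin{proposition}\label{hyperelliptic}
In this family, $\mathrm{(H)}$ and $\mathrm{(KS)}$ hold on an open subset of $B$ of full measure.
\end{proposition}

\begin{proof}
Condition (H) holds everywhere by Lemma \ref{planes}$(b)$. Identify $\psi \in \C^3$ with the holomorphic $1$-form $\psi^t dz$ on the curve. The Hodge inner product of $\psi$ and $\chi$ is then $\psi^t Y \bar\chi$. For $\chi = Y^{-1}\bar v$ it equals $\psi^t v$, so the dual of $\C^3/\C v$ is the orthogonal complement of $\chi$. Therefore (KS) fails if and only if there are two nonzero orthogonal forms $\psi,\chi$ with $\psi^t (d\tau) \chi = 0$.

Write $\psi = p(x)dx/u$ and $\chi = q(x)dx/u$, where $p$ and $q$ have degree at most two. By Rauch's variational formula \cite{Ra59}, $\psi^t (\partial \tau/\partial a_i)\chi$ is a nonzero constant times the residue of $\psi\chi/dx$ at the ramification point over $a_i$. This residue is $2p(a_i)q(a_i)/R'(a_i)$. If all four residues vanish, then up to scalars and a permutation of the $a_i$,
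$$ p = (x-a_1)(x-a_2), \qquad q = (x-a_3)(x-a_4). $$
The inner product of the corresponding forms is a nonzero constant times the area integral
$$ I(a_1,\dots,a_4) = \int_{\C} \frac{p \bar q}{|R|}. $$
The function $I$ is real analytic on the connected space of allowed quadruples, since the bilinear relations express it in terms of periods. The absolute value of the integrand is $|x^3-x|^{-1}$, which is integrable and independent of the $a_i$. By dominated convergence, $I$ tends to $\int_\C |x^3-x|^{-1} > 0$ as $(a_3,a_4) \to (a_1,a_2)$. Thus the zero set of $I$ is closed and has measure zero.
\end{proof}

For arbitrary $g \geq 3$, put $m = g(g+1)/2$. The function fields of $C^m$ and of the moduli space of principally polarized abelian varieties with level three structure are both finite over $\C(x_1,\dots,x_m)$. A suitable smooth projective model $\bar B$ of a compositum has a generically finite morphism onto $C^m$, and contains a dense Zariski open set $B$ which is \'etale over the moduli space. Let $\A \to B$ be the pullback of the universal family.

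\begin{proposition}\label{universal}
For any irreducible algebraic subvariety $Z \subset \A$ of codimension two which dominates $B$, conditions $\mathrm{(H)}$ and $\mathrm{(KS)}$ hold on an open subset of $B$ of full measure.
\end{proposition}

\begin{proof}
For almost all $y$, the fiber $A_y$ is simple and $Z_y$ has pure dimension $g-2$, so Lemma \ref{planes} applies. Since $d\tau$ maps onto the space of symmetric matrices, the map in (KS) is surjective. Its rank is $g-1 \geq 2$.
\end{proof}

\subsection{A one-parameter family of abelian surfaces}

Now let $g=2$ and $m=1$. For a local coordinate $y$ on $B$ and $v \in \C^2$, put
$$ Q(y,v) = \det \left( v, \tau'(y) Y(y)^{-1} \bar v \right), \qquad E_j = \frac{\partial Q}{\partial y}\frac{\partial \bar Q}{\partial v_j} - \frac{\partial \bar Q}{\partial y}\frac{\partial Q}{\partial v_j} \quad (j=1,2). $$
These are bihomogeneous polynomials in $(v,\bar v)$, with coefficients real analytic in $y$. A change of the coordinate $y$ multiplies $Q$ by a unit, and multiplies $E_j$ by a unit modulo $Q$ and $\bar Q$.

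\begin{lemma}\label{twist}
There is a family $\A \to B$ of principally polarized abelian surfaces over a dense Zariski open subset of a smooth projective curve $\bar B$ of genus at least two, with the following property. For $y$ in a dense open subset of the universal cover of $B$, the functions $Q,E_1,E_2$ have no common zero $v \neq 0$.
\end{lemma}

\begin{proof}
Any $2$-jet of an arc in the moduli space with level three structure is realized by a map from a smooth algebraic curve, as one sees in \'etale coordinates. We may raise the genus by a cover which is unramified over the marked point. Thus we can arrange that, near some point,
$$ \tau(y) = \begin{pmatrix} i & 0 \\ 0 & i \end{pmatrix} + y \begin{pmatrix} 1 & 0 \\ 0 & 2 \end{pmatrix} + \frac{y^2}{2} \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix} + O(y^3). $$
Treat $v$ and $\bar v$ as independent variables. By elimination theory, the set of $y$ for which $Q,\bar Q,E_1,E_2$ have a common zero on ${\mathbb P}^1 \times {\mathbb P}^1$ is a real analytic subset of the universal cover. It is enough to show that it does not contain $y=0$.

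At this point, $Q = 2v_1\bar v_2 - v_2 \bar v_1$ and $\bar Q = 2v_2 \bar v_1 - v_1 \bar v_2$. Their common zeros are $(e_1,e_1)$ and $(e_2,e_2)$, where $e_1,e_2$ is the standard basis. Moreover, $Q(y,e_1) = y + O(|y|^2)$ and $Q(y,e_2) = -y+O(|y|^2)$. Hence $E_2 = 2$ at the first zero, and $E_1 = 1$ at the second.
\end{proof}

\section{Holomorphic balls in the blowups}

We now estimate admissible maps. Fix a coordinate ball $U \subset B$ and a compact set $K \subset U$, and consider holomorphic maps
$$ F = (y,f): \BB^n \longrightarrow K \times \C^g. $$
The coordinates of the source are $w_1,\dots,w_n$, and $\partial_1 = \partial/\partial w_1$. We continue to write $\eta$, $\tau$, $b$ for the pullbacks by $F$, and $\|\eta\|$ denotes the pointwise operator norm. The constants in $O(\cdot)$ and $\lesssim$ never depend on $F$.

\subsection{The rank of the Betti form}

The first step is to show that if $\eta$ is large on a ball, and nowhere much larger than at the center, then it has rank one up to a bounded error.

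\begin{proposition}\label{rank}
Assume that $\mathrm{(H)}$ holds on $K$, and fix $n \geq 2$ and $A \geq 1$. There is $r>0$ with the following property. Let $F$ be admissible, with $N = \|\eta(0)\| \geq 1$ and $\|\eta\| \leq AN$ on $\BB^n$. After a unitary change of the $w_i$ and a renumbering of the $\eta_j$, we have on $r\BB^n$:

$(a)$ $|\eta_1(\partial_1)| \gtrsim N$, so that $\mu_j = \eta_j(\partial_1)/\eta_1(\partial_1)$ is bounded;

$(b)$ $\eta_j = \mu_j \eta_1 + O(1)$;

$(c)$ the derivatives of order at most two of the coefficients of $\eta_1 \wedge \eta_j$ are $O(N^{9/8})$.
\end{proposition}

\begin{proof}
Given any point of $\BB^n$, we may translate $F$ by an element of $\Lambda$ so that the Betti coordinates are $O(1)$ at that point. This changes neither $\eta$ nor admissibility. By \eqref{eta}, the Betti coordinates, and hence $f$, are then $O(N)$ on $\BB^n$. Cauchy's estimates for $f$ and $\tau$ show that the derivatives of $\eta$ of any fixed order are $O(N)$ on $\frac34\BB^n$. We may assume that $|\eta_1(\partial_1)| \geq N/\sqrt g$ at the origin. Then $(a)$ holds on the closure of $3r\BB^n$ for some fixed $r<1/6$.

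On this closed ball, let $\sigma(w)$ be the norm of the restriction of $\eta$ to the kernel of $\eta_1$. Splitting a vector $V$ into a multiple of $\partial_1$ and an element of this kernel gives
\begin{equation}\label{split}
\eta_j = \mu_j\eta_1 + O(\sigma), \qquad |\eta(V)| \lesssim |\eta_1(V)| + \sigma |V|.
\end{equation}
We claim that $\sigma = O(1)$ on $2r\BB^n$.

Otherwise, take a sequence of maps for which the supremum of $\sigma$ on $2r\BB^n$ tends to infinity. We omit the index from the notation. Let $w^0$ maximize $(3r-|w|)\sigma(w)$, and put $\delta = 3r-|w^0|$ and $\sigma_0 = \sigma(w^0)$. Then
$$ \delta\sigma_0 \to \infty, \qquad \sigma_0 \leq AN, \qquad \sigma \leq 2\sigma_0 \ \text{ on } \ w^0 + \tfrac{\delta}{2}\BB^n. $$
Translate $F$ so that $f(w^0) = O(1)$. Choose a unit vector $e$ such that $\eta_1(e)=0$ and $|\eta(e)| = \sigma_0$ at $w^0$. At this point we have $df = \eta + O(1)$. The function
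$$ h(\zeta,\omega) = N^{-1}\left( f_1(w^0 + \zeta \partial_1 + \omega e) - f_1(w^0) \right) $$
is therefore bounded on a fixed bidisc, with $|\partial_\zeta h(0)| \gtrsim 1$ and $\partial_\omega h(0) = O(1/N)$. By the implicit function theorem, the equation $h(\zeta,\omega) = u$ has a holomorphic solution $\zeta(u,\omega)$ on a smaller fixed bidisc. It has bounded first derivatives, $\zeta(0)=0$, and $\partial_\omega\zeta(0) = O(1/N)$. Define
$$ \Phi(s_1,s_2) = w^0 + \zeta\left( \frac{s_1}{N}, \frac{s_2}{\sigma_0} \right)\partial_1 + \frac{s_2}{\sigma_0}e, \qquad \varphi = f \circ \Phi. $$
For a small fixed $c>0$, the map $\Phi$ is defined on the ball $|s| \leq c\delta\sigma_0$, satisfies $\|d\Phi\| \lesssim 1/\sigma_0$, and takes values in $w^0 + \frac{\delta}{2}\BB^n$. By construction, $d\varphi_1 = ds_1$.

Formula \eqref{eta} gives $d\varphi = \Phi^*\eta + O(|\varphi|/\sigma_0)$. Combining this with \eqref{split}, we get
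$$ \|d\varphi\| \lesssim \|\Phi^*\eta_1\| + \sigma_0\|d\Phi\| + |\varphi|/\sigma_0 \lesssim 1 + |\varphi|/\sigma_0. $$
Since $\varphi(0) = O(1)$ and $|s| \lesssim \sigma_0$, Gronwall's inequality along rays yields $|\varphi| \lesssim \sigma_0$. Hence $\|d\varphi\| = O(1)$ on balls whose radii tend to infinity. Along a subsequence, $\varphi$ converges locally uniformly on $\C^2$ to an affine map, and $y \circ \Phi$ converges to a constant in $K$.

The first coordinate of $\partial\varphi/\partial s_1$ is $1$, and that of $\partial\varphi/\partial s_2$ is $0$. Also,
$$ \frac{\partial\varphi}{\partial s_2}(0) = \frac{\eta(e) + O(1)}{\sigma_0} $$
has norm tending to $1$. So the limit parametrizes an affine plane. By (H) and Lemma \ref{stable}, the preimage of $\tilde Z$ under $F \circ \Phi$ eventually has an isolated point. This contradicts admissibility, and proves the claim.

The claim gives $(b)$ on $2r\BB^n$, so $\eta_1 \wedge \eta_j = O(N)$ there. The derivatives of $\eta_1 \wedge \eta_j$ of order at most $16$ are $O(N^2)$. Part $(c)$ follows from the interpolation inequality $\|\cdot\|_{C^2} \lesssim \|\cdot\|_{C^0}^{7/8}\|\cdot\|_{C^{16}}^{1/8}$.
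\end{proof}

\subsection{Bounds for the Jacobian}

In this subsection $n = m+g$, and both (H) and (KS) are assumed to hold on $K$. Let $J$ be the Jacobian determinant of $F$. It is a holomorphic function. Since the entries of $d\tau$ are combinations of the $dy_i$,
\begin{equation}\label{jac}
J \, dw_1 \wedge \dots \wedge dw_n = dy_1 \wedge \dots \wedge dy_m \wedge \eta_1 \wedge \dots \wedge \eta_g.
\end{equation}

\begin{lemma}\label{small}
In the situation of Proposition \ref{rank}, $J = O(N^{-3/4})$ on $r\BB^n$.
\end{lemma}

\begin{proof}
Put $v = \eta(\partial_1)$ and $\chi = \frac{i}{2}Y^{-1}\bar v$, so that $|\chi|$ is comparable to $N$. Let $\theta = (d\tau)\chi$. This is a $\C^g$-valued form of size $O(N)$. By \eqref{eta} and \eqref{dbar}, $\partial\eta/\partial\bar w_1 = -\theta$. Using Proposition \ref{rank}$(b)$, we obtain for $j \geq 2$
$$ \frac{\partial}{\partial \bar w_1}(\eta_1 \wedge \eta_j) = -\theta_1 \wedge \eta_j - \eta_1 \wedge \theta_j = -\eta_1 \wedge (\theta_j - \mu_j\theta_1) + O(N). $$
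Let $\alpha_j = (\theta_j - \mu_j\theta_1)/|\chi|$. By Proposition \ref{rank}$(c)$, we have $\eta_1 \wedge \alpha_j = O(N^{1/8})$. Since $\|\eta_1\| \gtrsim N$, it follows that
\begin{equation}\label{kernel}
\alpha_j = O(N^{-7/8}) \quad \text{and} \quad \eta_j = O(1) \quad \text{on } \ker \eta_1.
\end{equation}

At a given point, $\alpha_2,\dots,\alpha_g$ are pullbacks of bounded covectors on $B$. The linear forms $z_j - \mu_j z_1$ are coordinates on $\C^g/\C v$, so these covectors are the components of the map in (KS), normalized by a scalar. The pair $(y,\mu)$ stays in a compact set. By (KS), two of the covectors thus have wedge product bounded away from zero. Complete them by bounded covectors to a basis of $T_y^*B$ whose determinant is bounded away from zero, and use this basis in place of the $dy_i$ in \eqref{jac}.

Now evaluate \eqref{jac} on an orthonormal basis whose last $n-1$ vectors span $\ker\eta_1$. The row of $\eta_1$ is $(O(N),0,\dots,0)$. By \eqref{kernel}, the complementary minor has bounded entries and two rows of size $O(N^{-7/8})$. Hence $J = O(N^{1-7/4})$.
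\end{proof}

We next remove the hypothesis on $\|\eta\|$. This requires two reparametrizations in the manner of Brody \cite{Br78}. The second has a logarithmic weight, as in Borel's growth lemma.

\begin{proposition}\label{bound}
The numbers $|J(0)|$ are bounded as $F$ ranges over all admissible maps $\BB^n \to K \times \C^g$.
\end{proposition}

\begin{proof}
Suppose that $|J(0)| \to \infty$ along a sequence. After shrinking the ball, we may assume that the maps are holomorphic near its closure. Take a point $w$ where $(1-|w|)^n|J(w)|$ is maximal, restrict to the ball of radius $(1-|w|)/2$ around it, and rescale. The new maps satisfy
$$ |J(0)| \to \infty, \qquad |J| \leq 2^n|J(0)| \ \text{ on } \BB^n. $$
By \eqref{jac}, $|J(0)| \lesssim \|\eta(0)\|^g$, so $\|\eta(0)\| \to \infty$.

Let $w^0$ maximize $(1-|w|)^{4n}\log^+\|\eta(w)\|$, and put
$$ \delta = 1-|w^0|, \qquad L = \log\|\eta(w^0)\|, \qquad \rho = \delta/L. $$
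Then $\delta^{4n}L \to \infty$. In particular $L \to \infty$, and eventually $\delta^{-2n} \leq L^{1/2}$ and $\log(1/\rho) = O(\log L)$. On $w^0 + \rho\BB^n$ we have
$$ \log\|\eta\| \leq L(1-1/L)^{-4n} = L + O(1). $$
Thus Lemma \ref{small} applies to $F(w^0+\rho w)$, with a fixed $A$ and with $N = \rho e^L$. For large $L$, it gives
\begin{equation}\label{upper}
\log |J| \leq -\tfrac34 L + O(\log L) \quad \text{on } w^0 + r\rho\BB^n.
\end{equation}

On the other hand, $u = \log|J| - \log(2^n|J(0)|)$ is plurisubharmonic and nonpositive. Its mean value on $\BB^n$ is at least $u(0) = -n\log 2$. Let $M(t)$ be the supremum of $u$ on $w^0+t\BB^n$, for $t \leq \delta$. Then
$$ -M(\delta/2) \leq (2/\delta)^{2n} \, n\log 2 = O(L^{1/2}). $$
Since $M$ is a convex function of $\log t$ and $M(\delta) \leq 0$,
$$ -M(r\rho) \leq -M(\delta/2)\log_2\frac{\delta}{r\rho} = O(L^{1/2}\log L). $$
As $|J(0)| \geq 1$, this contradicts \eqref{upper}.
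\end{proof}

\subsection{Large balls in families of abelian surfaces}

For $g=2$ the conclusion is the opposite one. Following Buzzard and Lu \cite{BL00}, who treated a single torus, we work in a real slab which misses $\tilde Z$. The issue is to fit large balls into the slab when the complex structure varies.

\begin{proposition}\label{vanish}
Let $g=2$, and let $S \subset \A$ be a closed analytic subset with at most $\ell$ points in each fiber. Assume either that $\tau$ is constant or that $d\tau \neq 0$ at $y^0 \in B$. Let $x \in A_{y^0}$ be a point outside $S$ such that $x-p$ has order greater than $\ell$, possibly infinite, for every $p \in S_{y^0}$. Then $\Psi_{\A \setminus S}$ vanishes at $x$.
\end{proposition}

\begin{proof}
An element $\xi \in \mathrm{Hom}(\Lambda,\Z) \cong \Z^4$ is a linear function of the Betti coordinates, and it induces a continuous map $\A_U \to \R/\Z$. On the fiber over $y^0$, it has the form $z \mapsto \im\det(v,z)$ for a unique $v \in \C^2$. The assignment $\xi \mapsto v$ extends to a real linear isomorphism $\R^4 \to \C^2$.

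For $p \in S_{y^0}$, the $\xi$ with $\xi(x-p) = 0$ in $\R/\Z$ form a subgroup of index greater than $\ell$. The complement of the union of these subgroups has positive density in $\Z^4$. If $d\tau \neq 0$ at $y^0$, then polarization shows that the covector
\begin{equation}\label{covector}
\det\left(v, (d\tau)Y^{-1}\bar v\right) \in T^*_{y^0}B
\end{equation}
is a nonzero polynomial in $\xi$, so it vanishes on a set of density zero. We can therefore fix $\xi \neq 0$ such that $\xi(x) \notin \xi(S_{y^0})$, and such that \eqref{covector} is nonzero unless $\tau$ is constant.

Let $\beta \in \R^4$ be the Betti coordinates of a lift of $x$. Since $\A \to B$ is proper, the preimage of $S$ contains no point $(y,z)$ for which $y$ is close to $y^0$ and $\xi(y,z)$ is close to $\xi(\beta)$.

Define $\beta',\beta'' \in \R^4$ by $\beta'_{y^0} = v$ and $\beta''_{y^0} = iv$. Both are annihilated by $\xi$. The holomorphic function
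$$ h(y) = \det(\beta'_y,\beta''_y) $$
vanishes at $y^0$. The $b$-components of $\beta'$ and $\beta''$ are $Y^{-1}\im v$ and $Y^{-1}\re v$, with $Y$ evaluated at $y^0$. Differentiating, we find that $dh(y^0)$ is the covector \eqref{covector}.

Choose $e \in \C^2$ with $\det(v,e)=1$. Near $y^0$ we can write $\beta''_y = \nu(y)\beta'_y + O(|h(y)|)e$, where $\nu$ is holomorphic and $\nu(y^0) = i$. Any $u \in \C$ equals $u' + u''\nu(y)$, with $u',u''$ real and $O(|u|)$. Then $u\beta'_y$ differs from $(u'\beta'+u''\beta'')_y$ by $O(|u h(y)|)$, so
\begin{equation}\label{drift}
\xi(y,u\beta'_y) = O(|u h(y)|).
\end{equation}

Suppose that $\tau$ is not constant. Take coordinates $y_1 = h, y_2,\dots,y_m$ centered at $y^0$. For $T>0$ and small $\epsilon>0$, define a map $(y,f)$ on the unit polydisc with coordinates $w_1,\dots,w_m,s,t$ by
\begin{gather*}
y_1 = \epsilon w_1 \exp(-T(t+1)), \qquad y_j = \epsilon w_j \quad (j \geq 2), \\
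f = \beta_y + \big( \exp(T(t+1)) - \exp T \big)\beta'_y + \epsilon s e.
\end{gather*}
Since $\re(t+1)>0$, all the $|y_j|$ are at most $\epsilon$. The real multiple $(\exp T)\beta'_y$ does not contribute to $\xi$. So \eqref{drift} gives $\xi(y,f) = \xi(\beta) + O(\epsilon)$, uniformly in $T$. For a fixed small $\epsilon$, we obtain maps to $\A \setminus S$ which send the origin to $x$. Their differentials at the origin are block triangular, with determinants of absolute value $\epsilon^{m+1}T$. Letting $T \to \infty$ proves the assertion.

If $\tau$ is constant, use instead $y = \epsilon w$ and $f = \beta_y + Ttv + \epsilon s e$.
\end{proof}

\subsection{A Picard theorem with parameters}

In the preceding construction, the base point has to move with $t$. We now show that the fiberwise alternative is impossible.

\begin{proposition}\label{picard}
Let $\A \to B$ be the family of Lemma \ref{twist}, let $U \subset B$ be a coordinate disc, and let $Z \subset \A_U$ be a nonempty finite union of sections. Then any admissible map $U \times \C \to \A_U$ which commutes with the projections to $U$ is independent of the second variable.
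\end{proposition}

\begin{proof}
Lift the map to $(y,t) \mapsto (y,f(y,t))$, and suppose that $\partial_t f$ is not identically zero. By Lemma \ref{twist} and the identity theorem, we may restrict to a closed disc $K = \{|y| \leq 1\}$ over which $Q,E_1,E_2$ have no common zero $v \neq 0$. Condition (H) holds by Lemma \ref{planes}$(a)$.

Replace $f(y,t)$ by $f(y,Tt)$, and let $T \to \infty$. Then $f(y,0)$ stays bounded, while the supremum of $|f|$ on $\frac12\BB^2$ tends to infinity by Liouville's theorem. Let $w^0 = (y^0,t^0)$ maximize $(1-|w|)\log^+|f(w)|$ on $\BB^2$. Put $\delta = 1-|w^0|$ and $L = \log|f(w^0)|$, so that $\delta L \to \infty$.

On the segment from $(y^0,0)$ to $w^0$, there is a point $w^1$ where $|\partial_t f| \geq e^L/2$. We have $1-|w^1| \geq \delta$ and $L^{-2} \leq \delta/L$. By the choice of $w^0$, it follows that $f = O(e^L)$ on $w^1 + L^{-2}\BB^2$. On the ball of half this radius, Cauchy's estimates show that $\eta = O(L^2e^L)$ and that the first derivatives of $\eta$ are $O(L^4e^L)$. Note that $\eta(\partial_t) = \partial_t f$. Hence Proposition \ref{rank} applies to the rescaled map on $w^1+L^{-5}\BB^2$, with $A=2$ and $N = e^{L+o(L)}$. By part $(c)$ of that proposition, the derivatives of order at most two of
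$$ D = (\eta_1 \wedge \eta_2)(\partial_t,\partial_y) = \det(\partial_t f, \partial_y f - \tau' b) $$
are at most $e^{9L/8+o(L)}$ at $w^1$. On the other hand, \eqref{dbar} gives
$$ \frac{\partial D}{\partial \bar t} = -\frac{i}{2} \, Q(y,\partial_t f). $$

Let $\partial_t f_j$ be the larger component of $\partial_t f$ at $w^1$, and let $l$ be the other index. Put $v = \partial_t f/\partial_t f_j$. Then $v$ is holomorphic near $w^1$, with $v_j=1$ and $|v_l(w^1)| \leq 1$. The function
$$ G = Q(y,v) = Q(y,\partial_t f)/|\partial_t f_j|^2 $$
and its first derivatives are at most $e^{-7L/8+o(L)}$ at $w^1$. The chain rule and Euler's identity give, at $(y,v)$,
$$ E_l = \frac{\partial G}{\partial y}\frac{\partial \bar Q}{\partial v_l} - \frac{\partial \bar G}{\partial y}\frac{\partial Q}{\partial v_l}, \qquad E_j + v_lE_l = \bar Q\frac{\partial Q}{\partial y} - Q\frac{\partial \bar Q}{\partial y}. $$
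Thus $Q$, $E_1$ and $E_2$ all tend to zero at $(y^0,v(w^1))$. These points stay in a compact subset of $K \times (\C^2 \setminus \{0\})$, which contradicts the choice of $K$.
\end{proof}

\subsection{Positivity and vanishing of the pseudovolume}

It remains to pass from the local statements to projective manifolds.

\begin{proof}[Proof of Theorem \ref{main}]
$(a)$ By the decreasing property of $\Psi$, we may replace $X$ by any smooth variety which maps dominantly and generically finitely to it. Thus we may assume that the Iitaka fibration is a smooth projective morphism $X \to B$ with a section, over a smooth quasi-projective base. Its fibers are elliptic curves or surfaces of Kodaira dimension zero.

Suppose first that the fibers are not birational to abelian surfaces. Then they are swept out by curves of geometric genus one. Indeed, Enriques and bielliptic surfaces have elliptic fibrations, and for projective K3 surfaces this is the theorem of Bogomolov--Mumford and Mori--Mukai \cite{MM83}. As the Hilbert scheme has countably many components, there is a smooth family ${\mathscr E}$ of genus one curves over a smooth base, with a dominant generically finite morphism ${\mathscr E} \to X$. Locally over its base, ${\mathscr E}$ is a quotient of $\Delta^{n-1} \times \C$, where $n = \dim X$. Hence $\Psi_{\mathscr E}=0$, and the assertion follows.

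In the remaining case, the relative Albanese map $X \to \A$ is an isomorphism over the complement of a subvariety $S \subset \A$ which is finite over $B$. The Kodaira--Spencer map of $\A \to B$ is algebraic, so either $\tau$ is locally constant or $d\tau \neq 0$ on a dense Zariski open set. The points excluded by the condition on orders in Proposition \ref{vanish} form a subvariety which is finite over $B$. That proposition therefore gives $\Psi_X = 0$ on a dense Zariski open set.

$(b)$ For arbitrary $k \geq 3$, take the family of Proposition \ref{universal} with $g=k$. For $k=3$ and a given $n \geq 7$, take the family of Proposition \ref{hyperelliptic}, with $m = n-3$ and $\bar B = C^m$. Let $X$ be a smooth projective compactification of a resolution of $\mathrm{Bl}_Z\A$, chosen so that the projection extends to a morphism $p: X \to \bar B$. For the second family, this can be done over $\Q$.

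The variety $\bar B$ is of general type, since it is generically finite over $C^m$. Over a base of general type, the Kodaira dimension of the total space is the dimension of the base plus the Kodaira dimension of the general fiber \cite{Vi83}. Thus $\kappa(X) = m = \dim X - k$.

Let $y^0 \in B$ be a point where (H) and (KS) hold, and such that $\bar B \to C^m$ is a covering over a neighborhood of the image of $y^0$. These points form an open set of full measure. Choose a small compact neighborhood $K$ of $y^0$ on which (H) and (KS) hold. By the Schwarz lemma for $C^m$, there are $r_0>0$ and a neighborhood $U_0$ of $y^0$ such that every holomorphic map $F:\BB^n \to X$ with $p(F(0)) \in U_0$ sends $r_0\BB^n$ into $p^{-1}(K)$. Here $n = \dim X$.

The induced map $r_0\BB^n \to \A$ is admissible, and it lifts to $K \times \C^g$. Proposition \ref{bound} bounds its Jacobian at the origin independently of $F$. On $p^{-1}(U_0)$, the pseudovolume $\Psi_X$ is therefore at least a positive constant times the pullback of
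$$ |dy_1 \wedge \dots \wedge dy_m \wedge dz_1 \wedge \dots \wedge dz_g|^2. $$
This pullback is a volume form away from the exceptional locus of $p^{-1}(B) \to \A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $\A \to B \subset \bar B$ be the family of Lemma \ref{twist}.

$(a)$ Let $p:X \to \bar B$ be a smooth projective compactification of the blowup of $\A$ along the zero section. As above, $\kappa(X)=1$, so Theorem \ref{main}$(a)$ applies. Suppose that $F:\Delta^2 \times \C \to X$ has rank three somewhere. Then it has rank three at some point $(w,t)$ whose image lies over $B$ and off the exceptional divisor. Since $\bar B$ is hyperbolic, $p \circ F$ does not depend on $t$. It maps a suitable small disc through $w$ isomorphically onto a disc $U \subset B$. By Proposition \ref{picard}, the resulting map $U \times \C \to \A$ does not depend on $t$. Hence $\partial_t F$ vanishes at $(w,t)$, a contradiction.

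$(b)$ Restrict $\A$ to a disc $\Delta \subset B$, and choose $\lambda \in \Lambda \setminus 2\Lambda$. Let $Z$ be the union of the zero section and the two-torsion section with Betti coordinates $\lambda/2$. Translation by the latter lifts to an involution $\iota$ of $\mathrm{Bl}_Z\A_\Delta$. Let $W$ be the quotient of $\mathrm{Bl}_Z\A_\Delta \times \C^*$ by the free involution $(x,u) \mapsto (\iota x,-u)$. The map
$$ W \longrightarrow \Delta \times \C^*, \qquad (x,u) \longmapsto (y(x),u^2) $$
is smooth and projective. Its fibers are abelian surfaces blown up at two points, which are Oka by \cite[Corollary 6.4.12]{Fo11}.

A section of this map is the same as a map $F:\Delta \times \C^* \to \mathrm{Bl}_Z\A_\Delta$ over $\Delta$ such that $F(y,-u) = \iota F(y,u)$. Choose $\beta \in \R^4$ outside $\R\lambda + \Lambda$. The Betti coordinates $\beta + \frac{\arg u}{2\pi}\lambda$ define a continuous map of this kind, which avoids $Z$. If $F$ were holomorphic, then Proposition \ref{picard}, applied to $F(y,e^t)$, would show that its projection to $\A_\Delta$ is independent of $u$. This is impossible, because translation by $\lambda/2$ has no fixed points.
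\end{proof}

\begin{thebibliography}{DGX26}

\bibitem[ACZ20]{ACZ20}
Y. Andr\'e, P. Corvaja and U. Zannier, \emph{The Betti map associated to a section of an abelian scheme}, Invent. Math. \textbf{222}, 161--202 (2020)
\bibitem[Ax72]{Ax72}
J. Ax, \emph{Some topics in differential algebraic geometry I: analytic subgroups of algebraic groups}, Amer. J. Math. \textbf{94}, 1195--1204 (1972)
\bibitem[Br78]{Br78}
R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. \textbf{235}, 213--219 (1978)
\bibitem[BL00]{BL00}
G. Buzzard and S. Lu, \emph{Algebraic surfaces holomorphically dominable by $\C^2$}, Invent. Math. \textbf{139}, 617--659 (2000)
\bibitem[Ch89]{Ch89}
E. M. Chirka, \emph{Complex analytic sets}, Kluwer (1989)
\bibitem[DGX26]{DGX26}
Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, Preprint, arXiv:2609.11883 (2026)
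\bibitem[Er06]{Er06}
A. Eremenko, \emph{Exceptional values in holomorphic families of entire functions}, Michigan Math. J. \textbf{54}, 687--696 (2006)
\bibitem[Fo11]{Fo11}
F. Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, first edition, Springer (2011)
\bibitem[FL11]{FL11}
F. Forstneri\v c and F. L\'arusson, \emph{Survey of Oka theory}, New York J. Math. \textbf{17a} (2011)
\bibitem[GG80]{GG80}
M. Green and P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 41--74 (1980)
\bibitem[Ko76]{Ko76}
S. Kobayashi, \emph{Intrinsic distances, measures and geometric function theory}, Bull. Amer. Math. Soc. \textbf{82}, 357--416 (1976)
\bibitem[La12]{La12}
F. L\'arusson, \emph{Deformations of Oka manifolds}, Math. Z. \textbf{272}, 1051--1058 (2012)
\bibitem[MM83]{MM83}
S. Mori and S. Mukai, \emph{The uniruledness of the moduli space of curves of genus 11}, Lecture Notes in Math. \textbf{1016}, 334--353 (1983)
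\bibitem[Ra59]{Ra59}
H. E. Rauch, \emph{Weierstrass points, branch points, and moduli of Riemann surfaces}, Comm. Pure Appl. Math. \textbf{12}, 543--560 (1959)
\bibitem[Vi83]{Vi83}
E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1}, 329--353 (1983)
\bibitem[Vo03]{Vo03}
C. Voisin, \emph{On some problems of Kobayashi and Lang; algebraic approaches}, Current Developments in Mathematics, 53--125 (2003)
\bibitem[Wi07]{Wi07}
J. Winkelmann, \emph{On Brody and entire curves}, Bull. Soc. Math. France \textbf{135}, 25--46 (2007)
\bibitem[WZ26]{WZ26}
J. Wu and C. Zhou, \emph{The Oka locus, the Kobayashi--Eisenman pseudovolume and holomorphic dominability}, Preprint, arXiv:2612.19985 (2026)

\end{thebibliography}
\end{document}
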